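# Multipoint distribution of the KPZ equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the joint Laplace transform of the narrow wedge solution of the KPZ (stochastic heat) equation at any finite time and any number of spatial points. The answer is an absolutely convergent series of contour integrals. It is the limit of a similar formula for the stochastic six vertex model, which we prove without any smallness assumption on the parameters. As an application we find the leading finite-time correction to the Airy$_2$ process.

**Contents.** 1. Introduction. 2. General definitions. 3. An electrostatic inequality. 4. Hall–Littlewood processes and observables. 5. The KPZ equation.

## 1. Introduction

Let $Z$ solve the stochastic heat equation with space-time white noise $\dot W$,
$$\partial_tZ=\tfrac12\partial_x^2Z+Z\dot W,\qquad Z(0,\cdot)=\delta_0 .$$
Then $\log Z$ is the narrow wedge solution of the Kardar–Parisi–Zhang equation. Its one-point distribution was found in 2010 in [ACQ], [SS], [CDR], [Do1]. The large time limit of the spatial process is now known to be the Airy$_2$ process [QS], [V]. To our knowledge, no exact formula has been proved for the joint distribution at finite time, even for two points. This paper gives one for any number of points.

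There have been several approaches to this problem. The joint moments of $Z$ are explicit [BC], but they grow too fast to be summed. Prolhac and Spohn [PS] obtained a Fredholm determinant from the replica method under a factorization assumption; see also the replica computations in [Do2], [ISS]. Nguyen and Zygouras [NZ] found exact joint Laplace transforms for the log-gamma polymer, but their two-point asymptotics are formal. Dimitrov [Di] derived and rigorously analyzed a two-point series for the stochastic six vertex model, under restrictions on the parameters that exclude the scaling to the KPZ equation.

The last two works are the closest to ours, and they meet the same obstacle. Their series look like a product of two Fredholm expansions, but the term of index $(k_1,k_2)$ contains $k_1k_2$ additional cross factors. A direct estimate of these factors loses $e^{ck_1k_2}$, which factorials cannot absorb.

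We start from the method of Borodin, Corwin, Gorin and Shakirov [BCGS]. One writes the average of a single level observable as a formal identity of symmetric functions, and then glues copies of it with the Macdonald pairing. In [BCGS] this gives multilevel moments. We glue entire Fredholm expansions, and we control the result by viewing the integrand as the Boltzmann weight of a gas of charges. For suitable contours the energy of this gas is bounded below linearly in the number of charges (Proposition 3.1).

We highlight two results. Fix $t>0$ and set
$$\bar Z(x)=e^{x^2/2t+t/24}\,Z(t,x).$$

**Theorem 1.1.** *Take $m\ge1$, points $x_1<\dots<x_m$ and $u_1,\dots,u_m>0$. Put $d_{ab}=(x_b-x_a)/t$, and choose $\delta>0$ with $\delta\le 1/(8m^2)$ and $4\delta\le d_{a,a+1}$ for all $a<m$. Then*
$$
\begin{aligned}
\mathbb E\,e^{-\sum_a u_a\bar Z(x_a)}=\sum_{k_1,\dots,k_m\ge0}\int\!\cdots\!\int&\ \prod_{a<b}\prod_{i=1}^{k_a}\prod_{j=1}^{k_b}\frac{\Gamma(d_{ab}+v^a_i-w^b_j)\,\Gamma(d_{ab}+w^a_i-v^b_j)}{\Gamma(d_{ab}+v^a_i-v^b_j)\,\Gamma(d_{ab}+w^a_i-w^b_j)}\\
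\times&\prod_{a=1}^m\frac{(-1)^{k_a}}{(k_a!)^2}\det\Big[\frac1{v^a_i-w^a_j}\Big]_{i,j=1}^{k_a}\det\Big[\frac{\pi}{\sin\pi(v^a_i-w^a_j)}\Big]_{i,j=1}^{k_a}\\
\times&\prod_{a=1}^m\prod_{i=1}^{k_a}u_a^{\,v^a_i-w^a_i}\,e^{\frac t6\left((v^a_i)^3-(w^a_i)^3\right)}\frac{dv^a_i\,dw^a_i}{(2\pi\mathbf i)^2},
\end{aligned}\tag{1.1}
$$
*where $v^a_i\in\delta+\mathbf i\mathbb R$ and $w^a_i\in-\delta+\mathbf i\mathbb R$, both lines being oriented upwards. The integrals and the series converge absolutely. The term of index $(k_1,\dots,k_m)$ has modulus at most*
$$\prod_{a=1}^m\frac1{(k_a!)^2}\Big(\frac{u_a^{2\delta}e^{t\delta^3/3}}{2\pi t\delta^3}\Big)^{k_a}.\tag{1.2}$$

**Remark 1.** For $m=1$ this is the known one-point Fredholm determinant. For general $m$ it determines all finite-dimensional distributions of $Z(t,\cdot)$.

**Remark 2.** The series is not presented as a single Fredholm determinant. We do not treat several distinct times.

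The bound (1.2) is uniform under the long time scaling, which leads to the second result. Let $\mathcal A$ be the stationary Airy$_2$ process [PrS].

**Theorem 1.2.** *Fix $\xi_1<\dots<\xi_m$ and let $\Phi(s)=\mathbb P(\mathcal A(\xi_a)\le s_a,\ 1\le a\le m)$. Put $\gamma=(t/2)^{1/3}$. As $t\to\infty$, locally uniformly in $s\in\mathbb R^m$,*
$$\mathbb E\exp\Big(-\sum_ae^{-\gamma s_a}\bar Z(2\gamma^2\xi_a)\Big)=\Phi(s)+\frac{\pi^2}{6\gamma^2}\sum_{a\le b}\frac{\partial^2\Phi}{\partial s_a\partial s_b}(s)+O(\gamma^{-3}).$$
*The left side has an asymptotic expansion to all orders in $\gamma^{-1}$.*

The formula for the stochastic six vertex model is Corollary 4.3.

## 2. General definitions

### 2.1. Symmetric functions

Throughout, $q=e^{-\varepsilon}\in(0,1)$ and $(z;q)_\infty=\prod_{j\ge0}(1-zq^j)$. Let $P_\lambda$ and $Q_\lambda=b_\lambda P_\lambda$ be the Hall–Littlewood functions with parameter $q$, see [M, Chapter III]. Here $b_\lambda>0$ and $Q_{\lambda/\nu}=b_\lambda b_\nu^{-1}P_{\lambda/\nu}$. In terms of the power sums $p_n$, the Cauchy identity reads
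$$\Pi(X;Y):=\sum_\lambda P_\lambda(X)Q_\lambda(Y)=\exp\sum_{n\ge1}\frac{1-q^n}{n}p_n(X)p_n(Y).$$

Let $\langle\cdot,\cdot\rangle_Y$ be the pairing in the variables $Y$ for which the $P_\lambda$ and the $Q_\lambda$ are dual bases. As in [BCGS, Sections 2.2 and 3.1], we use two of its properties:
$$\Psi_{\lambda,\kappa}(A;B):=\sum_\nu P_{\lambda/\nu}(A)Q_{\kappa/\nu}(B)=\big\langle P_\lambda(A,Y),Q_\kappa(B,Y)\big\rangle_Y,\tag{2.1}$$
$$\Big\langle f(Y),\ \exp\sum_{n\ge1}\frac{c_n\,p_n(Y)}n\Big\rangle_Y=f\Big|_{p_n=c_n/(1-q^n)}.\tag{2.2}$$

Take finite collections $A^1,\dots,A^m,B^1,\dots,B^m$ of numbers in $[0,1)$. The *Hall–Littlewood process* gives a sequence of partitions $(\lambda^1,\dots,\lambda^m)$ the probability
$$\frac{P_{\lambda^1}(A^1)\,\Psi_{\lambda^2,\lambda^1}(A^2;B^1)\cdots\Psi_{\lambda^m,\lambda^{m-1}}(A^m;B^{m-1})\,Q_{\lambda^m}(B^m)}{\prod_{a\le b}\Pi(A^a;B^b)}.\tag{2.3}$$

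### 2.2. Signed configurations

A *configuration* of size $k$ is a list $\mu=(v_1,\dots,v_k;w_1,\dots,w_k)$ of complex numbers. Its points have signs $e(v_i)=1$ and $e(w_i)=-1$. We identify $\mu$ with the signed measure $\sum e(z)\delta_z$, which has total mass zero. Write
$$D(\mu)=\sum_i(v_i-w_i),\qquad f[\mu]=\prod_{z\in\mu}f(z)^{e(z)},\qquad f[\mu,\mu']=\prod_{z\in\mu,\ z'\in\mu'}f(z-z')^{e(z)e(z')},$$
$$d^k\mu=\frac{(-1)^k}{(k!)^2}\prod_{i=1}^k\frac{dv_i\,dw_i}{(2\pi\mathbf i)^2}.$$
Since the total masses vanish, $f[\mu,\mu']=1$ whenever $\log f$ is an affine function.

Set
$$\operatorname{sh}(z)=\tfrac2\varepsilon\sinh\tfrac{\varepsilon z}2,\qquad g(z)=(q^z;q)_\infty,\qquad g_+(z)=g(1+z),\qquad C(\mu)=\det\Big[\frac1{\operatorname{sh}(v_i-w_j)}\Big].$$
Our integrands will contain the factor
$$\Delta_\varepsilon(\mu^1,\dots,\mu^m)=\prod_aC(\mu^a)^2\,g_+[\mu^a,\mu^a]\ \prod_{a<b}g[\mu^a,\mu^b].$$

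Define $\Delta_0$ in the same way with $\operatorname{sh}(z)=z$ and $g=1/\Gamma$. We have $(q^z;q)_\infty=(q;q)_\infty(1-q)^{1-z}/\Gamma_q(z)$, and the $q$-Gamma function $\Gamma_q$ tends to $\Gamma$. Hence $\Delta_\varepsilon\to\Delta_0$ as $\varepsilon\to0$, locally uniformly away from the poles.

For $\varepsilon=0$ the Cauchy determinant formula gives $C(\mu)g_+[\mu,\mu]=\det[\pi/\sin\pi(v_i-w_j)]$. With $c_a=-x_a/t$, the right side of (1.1) is therefore
$$\sum_{k_1,\dots,k_m}\int\Delta_0(\mu^1+c_1,\dots,\mu^m+c_m)\prod_au_a^{D(\mu^a)}\,e^{tz^3/6}[\mu^a]\,d^{k_a}\mu^a,\tag{2.4}$$
where $\mu+c$ is the translate of $\mu$ by $c$.

Finally, let $\theta(z)=(z;q)_\infty(q/z;q)_\infty$, and for $\zeta>0$ put $\Theta_\zeta(D)=\theta(-\zeta q^{-D})/\theta(-\zeta)$.

**Lemma 2.1.** *There are constants $K_\varepsilon$, tending to $1$ as $\varepsilon\to0$, such that*
$$|\zeta^{-D}\Theta_\zeta(D)|\le K_\varepsilon\exp\big(\tfrac\varepsilon2\operatorname{Re}D+\tfrac\varepsilon2(\operatorname{Re}D)^2\big).$$
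*Moreover, $\zeta^{-D}\Theta_\zeta(D)\to1$ as $\varepsilon\to0$, uniformly in $\zeta>0$ and locally uniformly in $D$.*

*Proof.* Put $j_0=\frac12+\varepsilon^{-1}\log\zeta$, and let $J$ be a random integer with $\mathbb P(J=j)$ proportional to $e^{-\varepsilon(j-j_0)^2/2}$. By the Jacobi triple product,
$$\zeta^{-D}\Theta_\zeta(D)=e^{\varepsilon D/2}\,\mathbb E\,e^{\varepsilon D(J-j_0)}.$$
For real $D$ the expectation equals $e^{\varepsilon D^2/2}\vartheta(j_0+D)/\vartheta(j_0)$, where $\vartheta(x)=\sum_je^{-\varepsilon(j-x)^2/2}$. So we may take $K_\varepsilon=\max\vartheta/\min\vartheta$, which tends to $1$ by Poisson summation. It also follows that $\varepsilon(J-j_0)\to0$ in probability with bounded exponential moments, uniformly in $\zeta$. This gives the second claim. ∎

## 3. An electrostatic inequality

Put $\delta_m=1/(8m^2)$.

**Proposition 3.1.** *Let $\varepsilon\ge0$ and let $c_1\ge\dots\ge c_m$ be real. Suppose that $|\operatorname{Re}z-c_a|\le\delta_m$ for all $z\in\mu^a$. Attach to each point $z$ of $\mu^1,\dots,\mu^m$ a radius $\rho(z)\in(0,\delta_m]$. Suppose that the open discs with these radii around any two points of opposite signs are disjoint (modulo $2\pi\mathbf i/\varepsilon$ if $\varepsilon>0$). Then*
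$$|\Delta_\varepsilon(\mu^1,\dots,\mu^m)|\,\exp\Big(\frac\varepsilon2\sum_a\big(\operatorname{Re}D(\mu^a)\big)^2\Big)\le\prod_z\frac1{\rho(z)}.$$

*Proof.* The case $\varepsilon=0$ follows by taking a limit, so let $\varepsilon>0$. Let $\mu$ be the union of the $\mu^a$. By the Cauchy determinant formula, $|C(\mu)|$ is the product of $|\operatorname{sh}(z-z')|^{e(z)e(z')}$ over unordered pairs of points. Also $|g(z)|=\varepsilon e^{-\varepsilon\operatorname{Re}z/2}|\operatorname{sh}(z)g_+(z)|$. Therefore
$$|\Delta_\varepsilon|=|R|\,|C(\mu)|\prod_a|C(\mu^a)|,\qquad R=\prod_{a\le b}g_+[\mu^a,\mu^b].\tag{3.1}$$
We show that the decay of the factors $C(\mu^a)$ compensates for the growth of $R$.

**Step 1: Smearing the charges.** This device is due to Onsager [On]. Replace each $\delta_z$ by the uniform probability measure on the circle of radius $\rho(z)$ around $z$. This turns $\mu^a$ into $\nu^a$ and $\mu$ into $\nu$. Define the energy
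$$\mathcal E(\nu)=-\iint\log|\operatorname{sh}(z-z')|\,d\nu(z)\,d\nu(z').$$

The function $\log|\operatorname{sh}|$ is subharmonic, and harmonic away from its zeros. Averaging it over two circles does not decrease its value for a pair of equal signs, and does not change it for a pair of opposite signs. The average of $\log|\operatorname{sh}(z-z')|$ over two copies of one circle of radius $\rho$ is at least $\log\rho$. Hence
$$\log|C(\mu)|\le-\tfrac12\mathcal E(\nu)-\tfrac12\sum_{z\in\mu}\log\rho(z),\tag{3.2}$$
and the same holds for each pair $\mu^a,\nu^a$.

**Step 2: Fourier expansion of the energy.** For $z=r+\mathbf iy$,
$$\log|\operatorname{sh}(z)|=-\log\varepsilon+\frac{\varepsilon|r|}2-\sum_{n\ge1}\frac{e^{-n\varepsilon|r|}\cos n\varepsilon y}{n}.$$
We may integrate term by term, because the real part of a uniform point on a circle has finite logarithmic energy. This gives $\mathcal E=\mathcal E_0+\sum_{n\ge1}\mathcal E_n/n$, where
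$$\mathcal E_0(\nu)=\varepsilon\int_{\mathbb R}\nu(\operatorname{Re}z>r)^2\,dr,\qquad\mathcal E_n(\nu)=\iint e^{-n\varepsilon|r-r'|}e^{-\mathbf in\varepsilon(y-y')}\,d\nu\,d\nu .$$
The kernel $e^{-p|r-r'|}$ is positive definite for $p>0$. So all these terms are nonnegative, and $\mathcal E(\nu)\ge0$.

The measure $\nu^a$ is supported in the strip $|r-c_a|\le h$, where $h=2\delta_m=1/(4m^2)$. Since $\int\nu^a(\operatorname{Re}z>r)\,dr=\operatorname{Re}D(\mu^a)$ and $2h\le1$, the Cauchy–Schwarz inequality gives
$$\varepsilon\big(\operatorname{Re}D(\mu^a)\big)^2\le\mathcal E_0(\nu^a).\tag{3.3}$$

**Step 3: The factor $R$.** Fix $n\ge1$ and put $p=n\varepsilon$. Define
$$I_a=\int e^{-p(r-c_a)}e^{-\mathbf ipy}\,d\nu^a,\qquad J_a=\int2\sinh\big(p(r-c_a)\big)\,e^{-\mathbf ipy}\,d\nu^a .$$
Both integrands are harmonic, so $\nu^a$ may be replaced by $\mu^a$. For $\operatorname{Re}z>-1$ we have $\log g_+(z)=-\sum_n\frac{e^{-n\varepsilon z}}{n(e^{n\varepsilon}-1)}$. Consequently
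$$\log|R|=-\sum_{n\ge1}\frac{\mathcal Q_n}{n(e^{n\varepsilon}-1)},\qquad\mathcal Q_n=\operatorname{Re}\sum_{a\le b}e^{-p|c_a-c_b|}\,I_a\,\overline{(I_b+J_b)}.$$
The matrix $[e^{-p|c_a-c_b|}]$ is positive semidefinite with unit diagonal. Thus the part of $\mathcal Q_n$ that is quadratic in $I$ is at least $\frac12\|I\|^2$, and
$$\mathcal Q_n\ge\tfrac12\|I\|^2-m\|I\|\,\|J\|\ge-\tfrac{m^2}2\|J\|^2.$$

For $|r|\le h$ we have the identity $2\sinh pr=e^{ph}\big(e^{-p|r-h|}-e^{-p|r+h|}\big)$. The Cauchy–Schwarz inequality for the kernel $e^{-p|r-r'|}$ now yields
$$|J_a|^2\le2(e^{2ph}-1)\,\mathcal E_n(\nu^a)\le4h(e^p-1)\,\mathcal E_n(\nu^a),$$
where the second inequality holds by convexity. Since $2m^2h=\frac12$, we obtain
$$\log|R|\le\frac12\sum_a\sum_{n\ge1}\frac{\mathcal E_n(\nu^a)}n.\tag{3.4}$$

Adding half of (3.3), summed over $a$, to (3.4) gives
$$\log|R|+\frac\varepsilon2\sum_a(\operatorname{Re}D(\mu^a))^2\le\frac12\sum_a\mathcal E(\nu^a).$$
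Combining this with (3.1), (3.2) and $\mathcal E(\nu)\ge0$ proves the proposition. ∎

## 4. Hall–Littlewood processes and observables

### 4.1. Single level observable

Let $\ell(\lambda)$ be the number of parts of $\lambda$. For $\zeta>0$ define
$$\mathcal O_\zeta(\lambda)=\frac1{(-\zeta q^{-\ell(\lambda)};q)_\infty},\qquad F_{X,Y}(z)=\frac{\prod_{\alpha\in X}(1+\alpha q^{-z})}{\prod_{\beta\in Y}(1+\beta q^{z})}.$$
In this section all integrands have period $2\pi\mathbf i/\varepsilon$ in each variable. Integration over a vertical line means integration upwards over one period.

The next statement is a form of an identity of Borodin [B2]; see also [Wa] and [BCGS, Section 4.3]. The use of the Ramanujan and Frobenius formulas in this context goes back to [B1] and [IS].

**Proposition 4.1.** *Let $\delta_1\ge r^+>r^-\ge-\delta_1$. Then*
$$\sum_\lambda\mathcal O_\zeta(\lambda)P_\lambda(X)Q_\lambda(Y)=\sum_{k\ge0}\Pi(X;Y)\int\Delta_\varepsilon(\mu)\,\Theta_\zeta(D(\mu))\,F_{X,Y}[\mu]\,d^k\mu,\tag{4.1}$$
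*with $\operatorname{Re}v_i=r^+$ and $\operatorname{Re}w_i=r^-$. This is an identity of formal series in $p_n(X)$ and $p_n(Y)$. For each coefficient the sum over $k$ converges absolutely.*

*Proof.* First let $X=(\alpha_i)$ and $Y=(\beta_j)$ consist of $N$ small positive numbers each. Consider the Macdonald polynomials with parameters $(p,q)$. By [M, Chapter VI] they diagonalize the operator
$$\sum_{I\subset\{1,\dots,N\}}\zeta^{|I|}q^{\binom{|I|}2}\prod_{i\in I,\,j\notin I}\frac{q\alpha_i-\alpha_j}{\alpha_i-\alpha_j}\prod_{i\in I}T_i,\qquad T_i:\alpha_i\mapsto p\alpha_i,$$
with eigenvalues $\prod_i(1+\zeta p^{\lambda_i}q^{N-i})$. The shift $T_i$ multiplies their Cauchy kernel by $\prod_j\frac{1-\alpha_i\beta_j}{1-q\alpha_i\beta_j}$, which does not involve $p$. So the mean eigenvalue under the Macdonald measure does not depend on $p$.

Compare $p=0$ with $p=q$, divide by $(-\zeta;q)_\infty$, and replace $\zeta$ by $\zeta q^{-N}$. The complement of $\{\lambda_i+N-i\}_{i\le N}$ in $\mathbb Z_{\ge0}$ is $\{N+i-1-\lambda'_i\}_{i\ge1}$. Hence the left side of (4.1), divided by $\Pi(X;Y)$, equals
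$$\mathbb E_{\rm Schur}\prod_{i\ge1}\big(1-\sigma(\lambda_i'-i)\big),\qquad\sigma(n)=\frac{\zeta q^{-1-n}}{1+\zeta q^{-1-n}}.\tag{4.2}$$
Here $\lambda$ has probability proportional to $s_\lambda(X)s_\lambda(Y)$.

Write $V=q^{-v}$ and $W=q^{-w}$. By [Ok], the points $\lambda_i'-i$ form a determinantal process with kernel
$$K(n,n')=\oint\!\!\oint\frac{F_{X,Y}(v)}{F_{X,Y}(w)}\,\frac{V^{-n-1}W^{n'}}{V-W}\,\frac{dV\,dW}{(2\pi\mathbf i)^2},\qquad|V|>|W|.$$
Expand the product in (4.2). This is legitimate because at most $N$ of the points are nonnegative and $\sum_{n<0}\sigma(n)<\infty$. Summing over the positions and symmetrizing in the $W_j$ gives
$$\sum_{k\ge0}\frac{(-1)^k}{(k!)^2}\oint\!\cdots\!\oint\det\Big[\frac1{V_i-W_j}\Big]\det\big[S(V_i,W_j)\big]\,F_{X,Y}[\mu]\prod_i\frac{dV_i\,dW_i}{(2\pi\mathbf i)^2},$$
where $S(V,W)=\sum_n\sigma(n)V^{-n-1}W^n$. For $1<|V/W|<q^{-1}$, Ramanujan's ${}_1\psi_1$ sum evaluates this series:
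$$S(V,W)=\frac{\Theta_\zeta(v-w)}{V-W}\cdot\frac{(q;q)_\infty^2}{(qV/W;q)_\infty(qW/V;q)_\infty}.$$
The Frobenius determinant formula then gives
$$\det[S(V_i,W_j)]=\det\Big[\frac1{V_i-W_j}\Big]\,\Theta_\zeta(D(\mu))\,g_+[\mu,\mu].$$
Changing variables from $V,W$ to $v,w$ yields (4.1) for our numerical $X,Y$.

By Proposition 3.1 and Lemma 2.1, the $k$th term is at most $\mathrm{const}^{k+1}/(k!)^2$, uniformly for small complex $X,Y$. So we may compare Taylor coefficients. Since $N$ is arbitrary, the formal identity follows. ∎

### 4.2. Multilevel observable

**Theorem 4.2.** *Consider the process (2.3). Let $F_a=F_{X,Y}$ with $X=A^1\cup\dots\cup A^a$ and $Y=B^a\cup\dots\cup B^m$. Choose*
$$\delta_m\ge r_1^+>r_1^->r_2^+>\dots>r_m^+>r_m^-\ge-\delta_m$$
*so close to $0$ that $|\alpha q^{-z}|<1$ and $|\beta q^z|<1$ on the lines $\operatorname{Re}z=r_a^\pm$, for all $\alpha\in\bigcup A^b$ and $\beta\in\bigcup B^b$. Then for all $\zeta_1,\dots,\zeta_m>0$,*
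$$\mathbb E\prod_{a=1}^m\mathcal O_{\zeta_a}(\lambda^a)=\sum_{k_1,\dots,k_m\ge0}\int\Delta_\varepsilon(\mu^1,\dots,\mu^m)\prod_{a=1}^m\Theta_{\zeta_a}(D(\mu^a))\,F_a[\mu^a]\,d^{k_a}\mu^a,\tag{4.3}$$
*with $\operatorname{Re}v_i^a=r_a^+$ and $\operatorname{Re}w^a_i=r_a^-$. The series converges absolutely.*

*Proof.* First treat the $A^a$ and $B^a$ as formal variables. Let $T_a(X;Y)$ denote the series (4.1) with $\zeta=\zeta_a$ and $r^\pm=r_a^\pm$. By (2.1), the left side of (4.3), multiplied by $\prod_{a\le b}\Pi(A^a;B^b)$, is obtained from the series
$$T_a(A^a,Y^{a-1};\,B^a,Y^a),\qquad a=1,\dots,m,\qquad Y^0=Y^m=\varnothing,$$
by pairing in $Y^1,\dots,Y^{m-1}$.

Each monomial in the $k$th term of (4.1) has equal degrees in $X$ and $Y$, as one sees by translating all integration variables vertically. Hence a fixed monomial in the $A$'s and $B$'s receives contributions only from bounded degrees in the $Y^a$. Its coefficient is a finite sum of products of absolutely convergent series. We may therefore perform the pairings separately for each $(k_1,\dots,k_m)$.

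Replace $Y^{a-1}$ by $\eta Y^{a-1}$ in $T_a$. The coefficient under consideration becomes a polynomial in $\eta$. The coefficient of each power of $\eta$ involves only finite sums, so it can be computed under the integral sign.

Put $\mu_n=\sum_{z\in\mu}e(z)q^{-nz}$. The integrand of (4.1) depends on $X$ and $Y$ through the factor
$$\exp\sum_{n\ge1}\frac1n\Big((1-q^n)p_n(X)p_n(Y)-(-1)^np_n(X)\mu_n+(-1)^np_n(Y)\mu_{-n}\Big).\tag{4.4}$$
By (2.2) and induction on $b$, the pairings in $Y^1,\dots,Y^{b-1}$ replace $p_n(X)$ on level $b$ by
$$\sum_{a\le b}\eta^{n(b-a)}p_n(A^a)+\frac{(-1)^n}{1-q^n}\sum_{a<b}\eta^{n(b-a)}\mu^a_{-n}.$$
Substitute this into (4.4) with $Y=B^b$ and $\mu=\mu^b$, and multiply over $b$. Two levels $a<b$ interact through
$$\exp\Big(-\sum_{n\ge1}\frac{\eta^{n(b-a)}\,\mu^a_{-n}\,\mu^b_n}{n(1-q^n)}\Big).$$
The ordering of the contours makes this series converge uniformly for $|\eta|\le1$. So we may set $\eta=1$, and the interaction becomes $g[\mu^a,\mu^b]$. The remaining factors become $\prod_{a\le b}\Pi(A^a;B^b)\prod_aF_a[\mu^a]$. This proves (4.3) coefficient by coefficient.

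Now take numerical $A^a,B^a$ and multiply all their elements by a complex number $s$ with $|s|\le1$. The left side of (4.3) is holomorphic in the open disc and continuous on its closure. By Proposition 3.1 with $c_a=0$ and Lemma 2.1, the terms on the right are at most $\prod_a\mathrm{const}^{k_a+1}/(k_a!)^2$, uniformly in $s$. The two sides have the same Taylor coefficients in $s$, so they agree at $s=1$. ∎

### 4.3. The stochastic six vertex model

Take $\alpha_i,\beta_j\in(0,1)$ for $i,j\ge1$. The model consists of up-right paths in $\mathbb Z_{\ge1}^2$ that share no edges. One path enters each row from the left, and none enters from below. A path arriving alone at the vertex $(i,j)$ goes straight with probability $\frac{1-\alpha_i\beta_j}{1-q\alpha_i\beta_j}$ if it is horizontal, and with $q$ times this probability if it is vertical. Otherwise it turns. Let $H(i,j)$ be the number of paths leaving the rectangle $[1,i]\times[1,j]$ through its top.

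We use the following theorem of [BBW], see also [BM]. Let $1\le i_1\le\dots\le i_m$ and $j_1\ge\dots\ge j_m\ge1$, and put $i_0=j_{m+1}=0$. Then $(H(i_a,j_a))_a$ has the same law as $(\ell(\lambda^a))_a$ under (2.3), with
$$A^a=(\alpha_i)_{i_{a-1}<i\le i_a},\qquad B^a=(\beta_j)_{j_{a+1}<j\le j_a}.$$

**Corollary 4.3.** *For such points and every $q\in(0,1)$, the expectation $\mathbb E\prod_a(-\zeta_aq^{-H(i_a,j_a)};q)_\infty^{-1}$ equals the right side of (4.3) with*
$$F_a(z)=\prod_{i\le i_a}(1+\alpha_iq^{-z})\Big/\prod_{j\le j_a}(1+\beta_jq^z).$$

## 5. The KPZ equation

Proposition 3.1, with $\varepsilon=0$ and $\rho\equiv\delta$, bounds $|\Delta_0|$ in (2.4) by $\delta^{-2\sum k_a}$. The remaining integrals are Gaussian, and they give (1.2). By Cauchy's theorem, each term is independent of the admissible choice of $\delta$. It remains to prove the equality (1.1). We do this first for points close to the origin, and then extend it by analyticity.

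### 5.1. The weakly asymmetric limit

Let $\mathsf h(\tau,n)$, $n\in\mathbb Z$, be the height function of the asymmetric exclusion process with $\mathsf h(0,n)=|n|$. Local minima rise by $2$ at rate $1$, and local maxima fall by $2$ at rate $q$. In the six vertex model take all $\alpha_i=\beta_j=\alpha$. Then $i+j-2H(i,j)$ is a discrete time version of $\mathsf h$, with time $(i+j)/2$ and position $i-j$.

We use two known limits. Both hold jointly in distribution for finitely many positions.

1. ([A].) Fix $q$ and $\tau$. If $N\to\infty$ and $N(1-\alpha^2)\to(1-q)\tau$, then $2N-2H(N+l,N-l)\to\mathsf h(\tau,2l)$.
2. ([ACQ].) Let $\varepsilon\to0$ and $\tau=8t\varepsilon^{-4}$, and let $l(x)$ be $2x\varepsilon^{-2}$ rounded towards zero. Then $\varepsilon^{-1}e^{(1-\sqrt q)^2\tau}q^{\mathsf h(\tau,2l(x))/2}\to Z(t,x)$.

With this $\tau$, put
$$\Lambda=\frac{(1-q)\tau}4\sim\frac{2t}{\varepsilon^3},\qquad\omega=\frac\Lambda N,\qquad\alpha=\frac{1-\omega}{1+\omega}.$$
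Given finitely many points $x$, we can choose $N=N(\varepsilon)$ so large that $\omega\to0$ and, jointly in distribution,
$$\varepsilon^{-1}e^{(1-\sqrt q)^2\tau}\,q^{N-H(N+l(x),\,N-l(x))}\longrightarrow Z(t,x).\tag{5.1}$$

### 5.2. Nearby points

**Proposition 5.1.** *The identity (1.1) holds if $|c_a|+\delta\le\delta_m$ for all $a$, where $c_a=-x_a/t$.*

*Proof.* Apply Corollary 4.3 at the points $(N+l_a,N-l_a)$, where $l_a=l(x_a)$, with
$$\zeta_a=u_a\,e^{x_a^2/2t+t/24}\,e^{(1-\sqrt q)^2\tau}\,q^N .$$
We have $1/(-\varepsilon y;q)_\infty\to e^{-y}$ uniformly in $y\ge0$. By (5.1), the expectation in Corollary 4.3 tends to the left side of (1.1). We must find the limit of the series. Below, $\varepsilon$ is small, $\omega\le\frac12$, and constants may depend on $t$, $\delta$ and the $x_a,u_a$.

**Step 1: The one-particle factor.** Let $U(z)=1+(1-\omega^2)\sinh^2(\varepsilon z/2)$. A direct computation gives
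$$(1+\alpha q^{-z})(1+\alpha q^z)=(1+\alpha)^2U(z),\qquad\frac d{dz}\log\frac{1+\alpha q^{-z}}{1+\alpha q^z}=\varepsilon\Big(1-\frac\omega{U(z)}\Big).$$
Also $(1-\sqrt q)^2\tau=4\Lambda\tanh(\varepsilon/4)$. Hence $\zeta_a^{D(\mu)}F_a[\mu]=e^{G_a}[\mu]$, where
$$G_a(z)=\Big(\log u_a+\frac{x_a^2}{2t}+\frac t{24}+\Lambda\big(4\tanh\tfrac\varepsilon4-\varepsilon\big)\Big)z+\Lambda\varepsilon\int_0^z\Big(1-\frac1{U(z')}\Big)dz'+l_a\log U(z).$$
Since $\Lambda(4\tanh\frac\varepsilon4-\varepsilon)\to-t/24$, we have, locally uniformly in $z$,
$$G_a(z)\longrightarrow\frac t6(z-c_a)^3+(z-c_a)\log u_a+\mathrm{const}.\tag{5.2}$$

**Step 2: The contours.** For real $y$ define the periodic functions $L(y)\ge0$ and $\varphi(y)$ by
$$e^{-L}=U(\mathbf iy)=1-(1-\omega^2)\sin^2\tfrac{\varepsilon y}2,\qquad\varphi=\frac L{e^L-1},$$
with $\varphi=1$ when $L=0$. Elementary estimates give
$$e^{-L}\le\varphi\le e^{-L/2},\qquad\varphi e^L\le1+L,\qquad|\sin\varepsilon y|\le3e^{-L/2}\min(1,\sqrt L).$$
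Since $|d\varphi/dL|\le\varphi$, they imply $|\varphi'(y)|\le2\varepsilon$. Moreover,
$$L(y)\ge\tfrac34(\varepsilon y/\pi)^2\qquad\text{for }|y|\le\pi/\varepsilon.\tag{5.3}$$

We have $U(r+\mathbf iy)-U(\mathbf iy)=(1-\omega^2)\sinh\frac{\varepsilon r}2\,\sinh(\frac{\varepsilon r}2+\mathbf i\varepsilon y)$. Therefore
$$\big|e^{L}U(r+\mathbf iy)-1\big|\le\chi:=\varepsilon^2+3\varepsilon\min(1,\sqrt L)\qquad\text{for }|r|\le\varphi(y).\tag{5.4}$$
In particular $F_a$ has no zeros or poles in this region.

We integrate over the curves $z=\kappa\varphi(y)+\mathbf iy$, $|y|\le\pi/\varepsilon$, with $\kappa=c_a+\delta$ for the $v^a_i$ and $\kappa=c_a-\delta$ for the $w^a_i$. To reach them, start from the lines $\operatorname{Re}z=\kappa\varphi_0$ with a small constant $\varphi_0>0$, and interpolate linearly. During this deformation the curves stay strictly ordered, within the region of (5.4), and within the strip $|\operatorname{Re}z|\le\delta_m$. No poles are crossed.

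To evaluate $G_a$ on such a curve, integrate first along the imaginary axis, where $U$ is real, and then horizontally. By (5.4),
$$\operatorname{Re}\int_0^z\Big(1-\frac1U\Big)=\kappa\varphi(1-e^L)+O(\varphi e^L\chi)=-\kappa L+O\big((1+L)\chi\big),$$
and $\log|U(z)|=-L+O(\chi)$. It follows that
$$\operatorname{Re}G_a(z)=-(\Lambda\varepsilon\kappa+l_a)L+O\big(1+\varepsilon^{-1}(\sqrt L+L)\big).$$
For $\kappa=c_a\pm\delta$ we have $\Lambda\varepsilon\kappa+l_a=\varepsilon^{-2}(\pm2t\delta+o(1))$. So for small $\varepsilon$ every point $z\in\mu^a$ satisfies
$$e(z)\operatorname{Re}G_a(z)\le\mathrm{const}-t\delta\,\varepsilon^{-2}L(\operatorname{Im}z).\tag{5.5}$$

**Step 3: Dominated convergence.** The values of $\kappa$ are at least $2\delta$ apart. For points $z,z'$ on different curves, with imaginary parts $y,y'$, this gives
$$|z-z'|\ge\max\big(|y-y'|,\ 2\delta\varphi(y)-|y-y'|\big)\ge\delta\varphi(y).$$
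The same holds with $\varphi(y')$, and for all translates by the period. So Proposition 3.1 applies with all centers equal to $0$ and with $\rho(z)=\frac\delta2\varphi(y)\ge\frac\delta2e^{-L}$.

Combine it with Lemma 2.1, (5.5) and (5.3). Apart from the factorials, the integrand of (4.3) in the variables $y$ is bounded by
$$K_\varepsilon^m\prod_z C_0\,e^{-c_0(\operatorname{Im}z)^2},$$
where $C_0,c_0>0$ depend neither on $\varepsilon$ nor on $k_1,\dots,k_m$. This bound is integrable, and its integral is summable against $\prod_a(k_a!)^{-2}$.

For fixed $y$ we have $\varphi(y)\to1$ and $\varphi'(y)\to0$. By (5.2), Lemma 2.1 and the convergence $\Delta_\varepsilon\to\Delta_0$, the integrand converges pointwise. After the translation of level $a$ by $c_a$, the limit of the series is (2.4). ∎

### 5.3. Arbitrary points

By the shear and reflection invariance of white noise, the continuous process $\bar Z$ is stationary, and $\bar Z(-\,\cdot)$ has the same law as $\bar Z$; see [ACQ]. Thus the left side of (1.1) depends on the $x_a$ only through the gaps $x_{a+1}-x_a$. The next lemma uses reflection positivity in the sense of Osterwalder and Schrader [OS].

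**Lemma 5.2.** *The left side of (1.1) is real analytic in each gap on $(0,\infty)$ when the other gaps are fixed.*

*Proof.* Call $f$ a *test functional* if it is a bounded, continuous, real function of the values of a path at finitely many points of $[0,\infty)$. We first show that
$$\mathbb E\big[f(\bar Z(-\,\cdot))\,f(\bar Z)\big]\ge0.\tag{5.6}$$

Consider the process (2.3) attached to the points $(N+l,N-l)$, where $l$ runs over a finite symmetric set containing $0$. Label its partitions $\lambda^{-n},\dots,\lambda^n$. We have $Q_\lambda=b_\lambda P_\lambda$ and $b_\lambda\Psi_{\lambda,\kappa}(A;A)=b_\kappa\Psi_{\kappa,\lambda}(A;A)$. Since all $\alpha_i$ and $\beta_j$ are equal, the weight (2.3) takes the form
$$b_{\lambda^0}\,\mathcal W(\lambda^0,\lambda^{-1},\dots,\lambda^{-n})\,\mathcal W(\lambda^0,\lambda^1,\dots,\lambda^n)$$
with one function $\mathcal W\ge0$. Given $\lambda^0$, the two halves are therefore independent and identically distributed. The prelimit version of (5.6) is then the mean of the square of a conditional expectation. Passing to the limit by (5.1) proves (5.6).

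For test functionals $f_1,f_2$ and $s\ge0$ put
$$\mathcal K_{f_1,f_2}(s)=\mathbb E\big[f_1(\bar Z(-\,\cdot))\,f_2(\bar Z(s+\cdot))\big].$$
This function is continuous. By stationarity and reflection invariance it is symmetric in $f_1,f_2$.

Apply (5.6) to linear combinations of shifts of $f$. By stationarity, the kernel $\mathcal K_{f,f}(s+s')$ is positive semidefinite. The Bernstein–Widder theorem [Wi] states that a continuous function on $(0,\infty)$ with this property is a convergent two-sided Laplace transform of a positive measure. In particular $\mathcal K_{f,f}$ is analytic there, and by polarization so is $\mathcal K_{f_1,f_2}$.

As a function of $s=x_{a+1}-x_a$, the left side of (1.1) equals $\mathcal K_{f_1,f_2}(s)$ for
$$f_1(\bar Z)=e^{-\sum_{b\le a}u_b\bar Z(x_a-x_b)},\qquad f_2(\bar Z)=e^{-\sum_{b>a}u_b\bar Z(x_b-x_{a+1})}.\qquad∎$$

*Proof of Theorem 1.1.* Allow the numbers $d_{a,a+1}$ to be complex, with real parts greater than $4\delta$. Their imaginary parts translate the configurations in (2.4) vertically, so Proposition 3.1 still gives the bound (1.2). The series is therefore holomorphic in these variables. It does not depend on $\delta$, so it is holomorphic whenever all $\operatorname{Re}d_{a,a+1}>0$.

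By Proposition 5.1 with $x_1=0$, the two sides of (1.1) agree when all gaps are small. By Lemma 5.2 we can remove this restriction one gap at a time. ∎

### 5.4. Long time asymptotics

*Proof of Theorem 1.2.* Put $\eta=\gamma^{-1}\le1$, and fix $\delta\le\delta_m$ with $4\delta\le\xi_{a+1}-\xi_a$ for all $a<m$. Apply Theorem 1.1 with $\eta\delta$ in place of $\delta$, and substitute $\eta z$ for each integration variable $z$.

Write $\tilde\mu^a=\mu^a-\xi_a$, and let $\tilde\mu$ be the union of these configurations. By $\Gamma(z)=\Gamma(1+z)/z$ and the Cauchy determinant formula, the expectation in Theorem 1.2 equals
$$\Phi_\eta(s)=\sum_{k_1,\dots,k_m}\int R(\eta)\,C(\tilde\mu)\prod_aC(\mu^a)\,e^{z^3/3-s_az}[\mu^a]\,d^{k_a}\mu^a.\tag{5.7}$$
Here $\operatorname{Re}v_i^a=\delta$, $\operatorname{Re}w_i^a=-\delta$, the determinants $C$ are taken with $\varepsilon=0$, and
$$\log R(\eta)=-\sum_{a\le b}\ \sum_{z\in\tilde\mu^a,\ z'\in\tilde\mu^b}e(z)e(z')\log\Gamma\big(1+\eta(z-z')\big).$$

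Proposition 3.1 gives $|R(\eta)C(\tilde\mu)\prod_aC(\mu^a)|\le\delta^{-2\sum k_a}$ for $\eta\in(0,1]$, and by continuity also for $\eta=0$. In the half-plane $\operatorname{Re}z\ge-\frac14$, every derivative of $\log\Gamma(1+z)$ is $O(1+|z|)$. Hence
$$|\partial_\eta^jR|\le\mathrm{const}_j\,|R|\prod_{z\in\tilde\mu}(2+|z|)^{4j}.$$
The Gaussian decay of the integrand absorbs these factors. So (5.7) may be differentiated term by term any number of times, and $\Phi_\eta(s)$ is smooth on $[0,1]\times\mathbb R^m$. Taylor's formula gives the expansion to all orders.

The quadratic term of $\log\Gamma(1+z)$ is $\pi^2z^2/12$. Since all configurations have total mass zero,
$$\log R(\eta)=\frac{\pi^2\eta^2}6\sum_{a\le b}D(\mu^a)D(\mu^b)+O(\eta^3).$$
Multiplying the integrand of (5.7) by $D(\mu^a)$ amounts to applying $-\partial/\partial s_a$. This gives the stated correction, with $\Phi_0$ in place of $\Phi$.

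It remains to identify $\Phi_0$. By antisymmetry we may replace each $C(\mu^a)$ by $k_a!\prod_i(v_i^a-w_i^a)^{-1}$. Next use
$$\frac{e^{-s(v-w)}}{v-w}=\int_s^\infty e^{-y(v-w)}\,dy.$$
Then $\Phi_0(s)$ becomes the Fredholm series of $\det(I-\mathsf K)$ on $\bigoplus_aL^2(s_a,\infty)$, where
$$\mathsf K(a,y;b,y')=\iint\frac{e^{v^3/3-yv-w^3/3+y'w}}{v-w+\xi_b-\xi_a}\,\frac{dv\,dw}{(2\pi\mathbf i)^2}.$$
The denominator has positive real part for $a\le b$ and negative real part for $a>b$. Therefore
$$\mathsf K(a,y;b,y')=\begin{cases}\displaystyle\int_0^\infty e^{-r(\xi_b-\xi_a)}\operatorname{Ai}(y+r)\operatorname{Ai}(y'+r)\,dr,&a\le b,\\[3mm]\displaystyle-\int_{-\infty}^0e^{-r(\xi_b-\xi_a)}\operatorname{Ai}(y+r)\operatorname{Ai}(y'+r)\,dr,&a>b.\end{cases}$$
This is the transpose of the extended Airy kernel of [PrS], so $\Phi_0=\Phi$. ∎
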